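\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lm}{Lemma}[section]
\newtheorem{Th}{Theorem}
\theoremstyle{definition}
\newtheorem{hyp}{Hypothesis}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\arsinh}{arsinh}

\title{Optimal regularity of extremal Lipschitz maps\\ in negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the maps of least Lipschitz constant into a negatively curved manifold. When this constant $L$ is larger than one, we show that it is attained by a map of class $C^{1,\min(L-1,1)}$, smooth outside the stretch lamination, and that the exponent is optimal for hyperbolic surfaces. We deduce that the stretch lamination is chain recurrent in every dimension, which answers a question of Gu\'eritaud and Kassel.
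\end{abstract}

\section{Introduction}

Let $X$ and $Y$ be smooth, complete, simply connected Riemannian manifolds whose sectional curvatures satisfy
$$-1\le K_X\le 0,\qquad K_Y\le -1 .$$
A group $\Gamma$ acts by isometries on both, properly discontinuously on $X$. All maps from $X$ to $Y$ are required to be equivariant, and $L$ is the infimum of their Lipschitz constants. A map is called extremal if it is $L$-Lipschitz. We write $\Lip_xf$ for the infimum of the Lipschitz constants of $f$ on the neighborhoods of $x$, and we set
$$\lambda:=\{x\in X:\ \Lip_xf=L\ \text{ for every extremal map } f\}.$$
An extremal map is called optimal if $\Lip_xf<L$ outside $\lambda$. We say that $f$ stretches a geodesic if it multiplies all the distances on this geodesic by $L$.

The basic example is a homotopy class of homeomorphisms between two closed hyperbolic surfaces. Then $\log L$ is the distance of Thurston \cite{Th}, and $\lambda$ is a geodesic lamination. This theory was extended to all dimensions by Gu\'eritaud and Kassel \cite{GK}, and to variable curvature in \cite{DK}. Other extremal maps have been obtained from harmonic maps \cite{PW}, from explicit pieces \cite{CT}, and as limits of $p$-harmonic maps \cite{DU}; see also \cite{Mo}. These constructions provide Lipschitz maps. Thurston's stretch maps are not $C^1$, and to our knowledge the existence of a $C^1$ extremal map was open even for surfaces.

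More is known when the target is the real line. The extremal maps are then the critical subsolutions of weak KAM theory, and $\lambda$ is the projected Aubry set. They can be chosen $C^1$ by \cite{FS} and $C^{1,1}$ by \cite{Be07}; the density of $C^{1,1}$ subsolutions and their smoothness outside the Aubry set are treated in \cite{BZ}. The $C^{1,1}$ results rely on the order of the real line. The purpose of this paper is to settle the question for maps, where the answer turns out to depend on $L$. We work under the following assumption, which holds in two standard settings described at the end of this introduction.

\begin{hyp}\label{h1}
We have $L>1$ and there exists an optimal map. The set $\lambda$ is nonempty and compact modulo $\Gamma$. It is a union of complete geodesics, called leaves, which are stretched by every extremal map.
\end{hyp}

We set $\alpha:=\min(L-1,1)$.

\begin{Th}\label{main}
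Under Hypothesis \ref{h1}, there exists an optimal map which is locally $C^{1,\alpha}$ on $X$ and $C^\infty$ on $X\setminus\lambda$. Every extremal map is a locally uniform limit of such maps.
\end{Th}

We do not try to make these maps injective. For surfaces, the next statement completes the determination of the best possible regularity.

\begin{Th}\label{sharp}
Consider the homotopy class of a homeomorphism between two closed hyperbolic surfaces, with $L>1$.
\begin{itemize}
\item If $\lambda/\Gamma$ is a finite union of closed geodesics, there is a $C^\infty$ optimal map.
\item Otherwise, no extremal map is $C^2$, and no extremal map is $C^{1,\alpha'}$ with $\alpha<\alpha'\le1$.
\end{itemize}
The second case occurs for each source surface and each value of $L>1$.
\end{Th}

The $\infty$-harmonic maps of \cite{DU} are extremal. They therefore admit no H\"older exponent for the derivative which is independent of the surfaces, in contrast with $\infty$-harmonic functions in the plane \cite{ES}.

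Our last result concerns the lamination itself. Let $\varphi_t$ be the geodesic flow of $X$, and $\hat\lambda$ the set of unit vectors tangent to the leaves. A closed $\e$-chain through $v_0\in\hat\lambda$ is a sequence $v_0,\dots,v_k$ in $\hat\lambda$, with $k\ge1$ and $v_k\in\Gamma v_0$, together with times $t_i\ge1$ such that $d(\varphi_{t_i}v_i,v_{i+1})\le\e$.

\begin{Th}\label{chain}
Under Hypothesis \ref{h1}, the flow on $\hat\lambda/\Gamma$ is chain recurrent: for each $\e>0$, a closed $\e$-chain passes through each vector of $\hat\lambda$.
\end{Th}

This was known for hyperbolic surfaces, see \cite{Th} and \cite[Proposition 9.4]{GK}, and for maps from a closed hyperbolic manifold to the circle \cite[Appendix A]{FLM}. Gu\'eritaud and Kassel ask in \cite[Appendix C]{GK} whether it holds for equivariant maps of $\Hy^n$ with $n\ge3$ and $L>1$. Theorem \ref{chain} gives a positive answer.

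The proofs rest on a function $r$ which measures how far a point is from lying on a stretched geodesic. We cover the vicinity of $\lambda$ by tubes of fixed length and of radius comparable to $r$. On each tube we replace the map by one with values in a single geodesic of $Y$, hence by a function. We lower the Lipschitz constant of this function by an amount $r^2$, and regularize it by the method of Lasry and Lions \cite{LL}. The technique of gluing such local regularizations with a partition of unity is taken from \cite{Be10,BZ}, where the constraint to be preserved is a pair of pointwise bounds. Our constraint bears on the derivative, and the main point is to build local maps which agree so closely that the gluing costs $o(r^2)$.

Here are the two settings in which Hypothesis \ref{h1} is satisfied.

\begin{hyp}\label{h2}
We have $X=Y=\Hy^n$, the action on $X$ is geometrically finite, $1<L<\infty$, and an extremal map exists.
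\end{hyp}

In this case, Hypothesis \ref{h1} is the conclusion of \cite[Theorem 1.3]{GK}.

\begin{hyp}\label{h3}
The action on $X$ is free and cocompact, $L>1$, and an extremal map exists (this is automatic for a homotopy class of maps between closed manifolds).
\end{hyp}

That Hypothesis \ref{h3} implies Hypothesis \ref{h1} follows from the method of \cite{GK}, as observed in \cite{DK} for two metrics on the same manifold. We give the argument in the Appendix.

\section{Preliminaries}

Hypothesis \ref{h1} is assumed until the Appendix. The constants implied by $O(\cdot)$, $\lesssim$ and $\asymp$ depend only on the actions and on the optimal map $f$ under consideration. Since $\lambda/\Gamma$ is compact, the geometry is uniformly bounded at bounded distance from $\lambda$ and from $f(\lambda)$. Vectors at nearby points are compared by parallel transport.

For three points $a,y,b$, we set
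$$\ex=d(a,y)+d(y,b)-d(a,b),\qquad \omega=\pi-\angle_y(a,b),\qquad S(a,b)=\sinh\tfrac12d(a,b).$$
We will use the following standard consequences of the curvature bounds, see \cite{BH}.
\begin{itemize}
\item[(G1)] In $Y$, we have $\ex\lesssim\omega^2$ if $\omega\le\pi/2$, and $d(y,[a,b])^2\lesssim\ex$ if $\ex\le1$.
\item[(G2)] If $d(y,a),d(y,b)\ge1/2$, then $\omega^2\lesssim\ex$. This holds in $X$, and in $Y$ for $y$ at bounded distance from $f(\lambda)$.
\item[(G3)] In $Y$, we have $\angle_y(p,p')\lesssim d(p,p')e^{-d(y,p)}$ if $d(p,p')\lesssim1$ and $d(y,p)\ge1/2$.
\item[(G4)] In $Y$, we have $S(a,a')S(b,b')\le S(a,b)S(a',b')+S(a,b')S(a',b)$. In the upper half-plane this is Ptolemy's inequality, and it extends to $Y$ by the four point condition \cite[II.1.11]{BH}.
\item[(G5)] The map $\varphi_t$ is $e^{|t|}$-Lipschitz for the Sasaki metric, because Jacobi fields satisfy $|(|J|^2+|J'|^2)'|\le4|J||J'|$.
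\item[(G6)] Let $(\tau,\nu)\in\R\times\R^{\dim X-1}$ be Fermi coordinates along a geodesic of $X$. The functions $\tau$ and $|\nu|$ are $1$-Lipschitz. On bounded sets, the Christoffel symbols are $O(|\nu|)$, and $d(x,x')=|x-x'|\big(1+O(|\nu|^2+|\nu'|^2)\big)$.
\end{itemize}
The inequality $L>1$ enters through the function $F(s)=\sinh^2(L\arsinh\sqrt s)$. An extremal map satisfies $S(fa,fb)^2\le F(S(a,b)^2)$. We have $F(0)=0$ and $F'(\sinh^2x)=L\sinh(2Lx)/\sinh(2x)$, so $F$ is $C^1$ and strictly convex.

We denote by $(1-\eta)f+\eta g$ the geodesic interpolation between two maps. For constant $\eta$, its Lipschitz constant on any set is at most the corresponding average. We will also use the barycenter $g$ of finitely many maps $g_i$ with weights $\chi_i$, defined by $\sum\chi_i\exp_g^{-1}g_i=0$, see \cite{Ka}. If the points $g_i(x)$ are within a small distance $\delta$ of each other, differentiating this equation in normal coordinates centered at $g(x)$ gives
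\begin{equation}\label{bar}
(1+O(\delta^2))\,dg=\sum_i\chi_i\,(1+O(\delta^2))\,dg_i+\sum_i g_i\,d\chi_i\qquad\text{at }x.
\end{equation}

A continuous map which agrees with an extremal map on $\lambda$, and satisfies $\Lip_x<L$ elsewhere, is optimal. To see this, cut a segment at its first and last points in $\lambda$.

\begin{lm}\label{smooth}
Every extremal map is a locally uniform limit of optimal maps which are smooth outside $\lambda$.
\end{lm}

\begin{proof}
If $h$ is extremal and $f$ is optimal, then $(1-\e)h+\e f$ is optimal, so it is enough to approximate $f$. Choose balls $B_j\Subset X\setminus\lambda$ whose translates form a locally finite cover of $X\setminus\lambda$, and an equivariant partition of unity indexed by the pairs $(\gamma,j)$. Near $\overline B_j$, the map $f$ is $L_j$-Lipschitz for some $L_j<L$. By mollification \cite{GW,Ka}, it is a uniform limit on $B_j$ of smooth maps $f_j$ with $|df_j|\le(L+L_j)/2$. The barycenter of the translates of the $f_j$ is smooth and equivariant. If each $f_j$ is close enough to $f$, it extends continuously by $f$ on $\lambda$, and its differential has norm less than $L$ by (\ref{bar}).
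\end{proof}

The next lemma allows us to work only near $\lambda$.

\begin{lm}\label{glue}
Let $f$ be optimal and smooth outside $\lambda$, and let $U$ be an invariant open neighborhood of $\lambda$. Let $g:U\to Y$ be equivariant and let $\tilde r:U\to[0,\infty)$ be invariant, both continuous, and smooth outside $\lambda$, with $\lambda=\{\tilde r=0\}$. Assume that, for each unit vector $v$ tangent to $U\setminus\lambda$, there is $m>0$ such that
\begin{equation}\label{four}
L-|dg(v)|\gtrsim m^2,\quad |d\tilde r(v)|\lesssim m,\quad d(f,g)\lesssim\tilde r,\quad |\langle dg(v),\exp_g^{-1}f\rangle|\lesssim\tilde r\,m.
\end{equation}
Then there is an optimal map $G=(1-\eta)f+\eta g$, smooth outside $\lambda$, which equals $g$ near $\lambda$ and $f$ outside $U$.
\end{lm}

\begin{proof}
Let $\xi$ be a smooth invariant cutoff, equal to $1$ near $\lambda$, with support in $U$ and compact modulo $\Gamma$. Let $\zeta$ be smooth and nondecreasing, with $\zeta(s)=s$ for $s\le1/2$ and $\zeta(s)=1$ for $s\ge2$. We take $\eta=\xi\cdot\zeta(\delta\tilde r^{-\e})$, which equals $1$ near $\lambda$.

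In the interior of $\{\xi=1\}$, we have $|d\eta(v)|\lesssim\e\eta\, m/\tilde r$. Let $a$ and $b$ be the components of $dg(v)$ and $df(v)$ along the segment from $f$ to $g$, and let $E=d\eta(v)\,d(f,g)$. The component of $dG(v)$ along this segment is $\eta a+(1-\eta)b+E$, whose square is
\begin{multline*}
\eta a^2+(1-\eta)b^2-\eta(1-\eta)(a-b)^2+2Ea+2E(1-\eta)(b-a)+E^2\\
\le \eta a^2+(1-\eta)b^2+2|Ea|+E^2/\eta .
\end{multline*}
The normal component is the value of a Jacobi field, whose squared norm is convex. Therefore
$$|dG(v)|^2\le\eta|dg(v)|^2+(1-\eta)|df(v)|^2+2|Ea|+E^2/\eta .$$
By (\ref{four}), the last two terms are $O(\e\eta m^2)$. We fix $\e$ so small that $|dG(v)|<L$ follows, for every $\delta$. The closure of $\{0<\xi<1\}$ is compact modulo $\Gamma$ and disjoint from $\lambda$, and $G\to f$ in $C^1$ on this set as $\delta\to0$. So $|dG|<L$ there too when $\delta$ is small.
\end{proof}

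We finally need two operators acting on $L$-Lipschitz functions $u:X\to\R$. The first is the value function of a discounted control problem,
$$Pu(x)=\max_c\int_0^\infty e^{-t}\big(u(c(t))-Lt\big)\,dt,$$
where $c$ ranges over the $1$-Lipschitz curves starting at $x$.

\begin{lm}\label{P}
We have $u-L\le Pu\le u$ and $\Lip_xPu\le L-(u-Pu)(x)$. Along a maximizing curve, $u\ge u(x)-L$.
\end{lm}

\begin{proof}
The first inequalities follow from the constant curve and from the Lipschitz bound. Going first to a point $x'$ at distance $h$ gives
$$Pu(x)\ge h\,u(x)+e^{-h}\big(Pu(x')-Lh\big)-O(h^2),$$
locally uniformly, which implies the second claim. Along a maximizing curve, $Pu(c(t))+L=\int_t^\infty e^{t-s}u(c(s))\,ds$ has derivative $Pu+L-u\ge0$. Hence $u(c(t))\ge Pu(c(t))\ge Pu(x)\ge u(x)-L$.
\end{proof}

The second is a symmetric Lasry--Lions operator. For $0<t\le1/L$, we set
$$Q_t^+u(x)=\max_{x'}\Big(u(x')-\frac{d(x,x')^2}{2t}\Big),\qquad Q_t^-u=-Q_t^+(-u),$$
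$$\Lambda u=\tfrac12\big(Q^-_{t/4}Q^+_tu+Q^+_{t/4}Q^-_tu\big).$$
The operator $\Lambda$ is odd and commutes with the addition of constants. Each of its two terms is computed at $x$ with a first optimal point $x_1$ and a second one $x_2$. We call them the contact points of $x$. The following is a form of the theorem of \cite{LL}; see \cite{Be07,AF} for manifolds.

\begin{lm}\label{LL}
The function $\Lambda u$ is $C^{1,1}$, with $|\Hess\Lambda u|\le8/t$. Moreover, $|\nabla\Lambda u(x)|$ is at most the largest value of $\Lip_{x'}u$ at the contact points $x'$ of $x$.
\end{lm}

\begin{proof}
It is enough to treat $Q^-_{t/4}v$, where $v=Q^+_tu$. The function $v$ is $L$-Lipschitz and the optimal points are at distance at most $1$, where $\Hess d^2/2\le2$. So $\Hess v\ge-2/t$ and $\Hess Q^-_{t/4}v\le8/t$. Along two geodesics $x(s)$ and $y(s)$, the bound $K_X\le0$ gives $(d(x,y)^2/2)''\ge(|\dot x|-|\dot y|)^2$. Hence
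$$\Big(v(y)+\frac{2d(x,y)^2}{t}\Big)''\ge-\frac2t|\dot y|^2+\frac4t(|\dot x|-|\dot y|)^2\ge-\frac4t|\dot x|^2 .$$
Taking for $y$ the segment between the minimizers at the two ends of $x$, we get $\Hess Q^-_{t/4}v\ge-4/t$. This proves the first claim. At $x_1$, the function $v$ is touched from above and from below by smooth functions, whose gradients must agree. It follows that $|\nabla Q^-_{t/4}v(x)|=4d(x,x_1)/t=d(x_1,x_2)/t$. The last number is at most $\Lip_{x_2}u$, by the maximality of $x_2$.
\end{proof}

\section{Almost stretched curves}

From now on, $f$ is an optimal map which is smooth outside $\lambda$. The defect of a $1$-Lipschitz curve $c:\R\to X$ is the nondecreasing Lipschitz function
$$D_c(t)=2Lt-d\big(fc(-t),fc(t)\big),\qquad t\ge0 .$$
We say that $c$ is a $\rho$-line through $c(0)$ if $\int_0^\infty e^{-t}D_c(t)\,dt\le\rho^2$. In this case $c(s+\cdot)$ is an $e^{|s|/2}\rho$-line, and for $-t\le s\le s'\le t$ we have
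\begin{equation}\label{defect}
L(s'-s)-L\,d\big(c(s),c(s')\big)\le L(s'-s)-d\big(fc(s),fc(s')\big)\le D_c(t)\le\rho^2e^t .
\end{equation}
Let $r(x)$ be the least $\rho$ such that a $\rho$-line passes through $x$. By Ascoli's theorem, the minimum exists and $r$ is lower semicontinuous. Since $f$ is optimal, $r$ vanishes exactly on $\lambda$.

In what follows, $\rho$ is small and the base points are at bounded distance from $\lambda$. The axis of a $\rho$-line $c$ is the unit speed geodesic $\gamma$ from $c(0)$ through $c(1)$, and its direction is $\dot\gamma(0)$. The last point of the next lemma plays the role of Mather's graph theorem \cite{Ma}.

\begin{lm}\label{lines}
Let $c$ be a $\rho$-line through $x$, with axis $\gamma$.
\begin{enumerate}
\item We have $d(c(t),\gamma(t))\lesssim\rho e^{|t|}$ for $|t|\le\log(1/\rho)$.
\item If $|s|\le2$ and $d(x',\gamma(s))\lesssim\rho$, then an $O(\rho)$-line with direction $\dot\gamma(s)+O(\rho)$ passes through $x'$.
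\item Any other $\rho$-line through $x$ has direction $\pm\dot\gamma(0)+O(\rho)$.
\end{enumerate}
\end{lm}

\begin{proof}
Let $v_k$ be the unit vector at $c(k)$ pointing to $c(k+1)$. By (\ref{defect}) and (G2), the segment $[c(k),c(k+1)]$ has length $1-O(\rho^2e^{|k|})$, stays within $O(\rho e^{|k|/2})$ of $c$, and makes an angle $O(\rho e^{|k|/2})$ with the next one. So $d(\varphi_1v_k,v_{k+1})\lesssim\rho e^{|k|/2}$, and (G5) gives
$$d(\varphi_kv_0,v_k)\lesssim\sum_{0\le j\le|k|}\rho e^{j/2}e^{|k|-j}\lesssim\rho e^{|k|}.$$
This proves the first point.

For the second, we can assume that $s=0$, by the first point and a shift of time. The function $d(c(-1),\cdot)+d(c(1),\cdot)$ has gradient $O(\rho)$ at $x$, so its value at $x'$ is at most $2+O(\rho^2)$. Replace $c|_{[-1,1]}$ by the unit speed broken geodesic through $c(-1),x',c(1)$, and shift time on the two remaining rays. The new curve has defect at most $D_c(t+1)+O(\rho^2)$ at each time $t\ge2$, and it has the required direction.

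For the third, let $c'$ be the other line and $\theta$ the angle between the two directions. Set $a_\pm=c(\pm1)$, $b_\pm=c'(\pm1)$, $s=\sinh^21$ and $\delta=\rho\sin\theta+\rho^2$. The four points are at distance $1-O(\rho^2)$ from $x$. Seen from $x$, the points $a_\pm$ are opposite up to $O(\rho)$, and so are $b_\pm$. Since $K_X\ge-1$, hinge comparison gives
$$S(a_\pm,b_\pm)^2\le s\sin^2\tfrac\theta2+O(\delta),\qquad S(a_\pm,b_\mp)^2\le s\cos^2\tfrac\theta2+O(\delta).$$
Applying (G4) to the four images, we obtain
$$F(s)-F\big(s\sin^2\tfrac\theta2\big)-F\big(s\cos^2\tfrac\theta2\big)\lesssim\delta .$$
The left side is a strictly concave function of $\sin^2(\theta/2)\in[0,1]$ which vanishes at both ends. It is therefore $\gtrsim\sin^2\theta$, and we conclude that $\sin\theta\lesssim\rho$.
\end{proof}

In particular, $r(x')\lesssim r(x)+d(x,x')$, so $r$ is small near $\lambda$. When $r(z)$ is small, we choose an $r(z)$-line $c_z$ through $z$, with direction $v_z$. No estimate depends on this choice. We use Fermi coordinates $(\tau,\nu)$ along its axis and set $B_z(a,b)=\{|\tau|\le a,\ |\nu|\le b\}$.

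\begin{lm}\label{tube}
There is $\e_0\in(0,1/10)$ such that $r(x)\asymp r(z)$ and $v_x=\pm\partial_\tau+O(r(z))$ for all $x\in B_z(\e_0,\e_0r(z))$.
\end{lm}

\begin{proof}
Lemma \ref{lines} gives $r(x)\lesssim r(z)$ and the estimate on $v_x$, with constants independent of $\e_0$. Consequently, the axis of $c_x$ passes within $O(\e_0r(z))$ of $z$, at a time $O(\e_0)$. The same lemma then gives $r(z)\lesssim r(x)+\e_0r(z)$, which is enough if $\e_0$ is small.
\end{proof}

For $z\notin\lambda$, we call $\T_z=B_z(\e_0/2,\e_0r(z)/2)$ the tube of $z$, and $B_z(\e_0/4,\e_0r(z)/4)$ its core. For a unit vector $v$ at $x$, we set
$$m(v)=r(x)+\theta(v),\qquad\text{where }\theta(v)\in[0,\pi/2]\text{ is the angle between }v\text{ and }\R v_x .$$

\begin{lm}\label{unity}
Let $U$ be a small uniform neighborhood of $\lambda$. There is a $\Gamma$-invariant family of tubes $\T_i$, locally finite and of bounded multiplicity in $U\setminus\lambda$, and a subordinate equivariant smooth partition of unity $\chi_i$ on $U\setminus\lambda$, such that
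$$|d\chi_i(v)|\lesssim m(v)/r,\qquad|\Hess\chi_i|\lesssim r^{-2}.$$
\end{lm}

\begin{proof}
Let $K$ be a compact set with $\Gamma K=\overline U$. In each level $K\cap\{2^{-k-1}<r\le2^{-k}\}$, choose points one after the other, each outside the cores of the previous ones. Cores contain balls of radius $\gtrsim2^{-k}$, so the process stops, and the cores then cover the level.

Suppose that the tubes of several chosen points contain $x$. By Lemma \ref{tube}, these points belong to a bounded number of levels and to a box $B_x(1,Cr(x))$. In the coordinates of $x$, their directions are $\pm\partial_\tau+O(r(x))$. Cut the box into cells of length $\delta$ and width $\delta r(x)$. If two of the points lie in the same cell, the axis of each passes within $O(\delta r(x))$ of the other, at a time $O(\delta)$. For a small fixed $\delta$, each is then in the core of the other, so they belong to different levels. This bounds the multiplicity.

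We now take all the translates of these tubes, indexed by pairs $(\gamma,z)$. The multiplicity remains bounded, by proper discontinuity. On each tube take a fixed bump function of $(\tau,\nu/r(z))$, equal to $1$ on the core, and divide by the sum. The estimates follow from $|d\nu(v)|\lesssim m(v)$, which holds by Lemma \ref{tube}.
\end{proof}

\section{The local models}

Let $\rho>0$, and let $c$ be a $\rho$-line through $z$, with Fermi coordinates $(\tau,\nu)$ and boxes $B(a,b)$ along its axis. We associate to $c$ and $\rho$ the objects
$$T=\log(1/\rho),\qquad p^\pm=fc(\pm T),\qquad\sigma=[p^-,p^+],\qquad\beta=\tfrac12\big(d(p^-,\cdot)-d(p^+,\cdot)\big).$$
Note that $d(f(z),p^\pm)=LT+O(1)$. We parametrize $\sigma$ by the unit speed geodesic $\ell$ such that $\beta(\ell(s))=s$. Then $\nabla\beta=\dot\ell$ on $\sigma$, and $\Hess\beta$ is bounded at bounded distance from $f(z)$. On $X$, we define
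$$d^\pm=d(p^\pm,f(\cdot)),\qquad w^\pm=d^\pm-Pd^\pm,$$
$$u^0=\tfrac12\,\beta\circ f+\tfrac14\,(Pd^--Pd^+)=\beta\circ f-\tfrac14\,(w^--w^+).$$
The function $u^0$ is $L$-Lipschitz, and it changes sign when $c$ is reversed. We call a function $u$ flat on a box if $u=u(z)+L\tau+O(\rho^2+|\nu|^2)$ there.

\begin{lm}\label{margin}
We have $L-\Lip_xu^0\gtrsim r(x)^2$ when $d(x,z)\le2$. On $B(1,1)$, the functions $u^0$ and $\beta\circ f$ are flat, and
$$w^\pm\lesssim\rho^2+|\nu|^2,\qquad d(f,\sigma)\lesssim\rho+|\nu| .$$
\end{lm}

\begin{proof}
We will use twice the following remark. Let $b$ and $\tilde b$ be nonnegative nondecreasing functions on $[0,\infty)$, with $\tilde b(0)=0$ and $\Lip\tilde b\lesssim1$. Assume that $\tilde b(t)\lesssim b(t)$ whenever $t\ge1$ and $b(t)$ is below a fixed small threshold. Then $\int e^{-t}\tilde b\lesssim\int e^{-t}b$. Indeed, if the threshold is reached at time $t_0$, the later times contribute $O(e^{-t_0})$ to the first integral and $\gtrsim e^{-t_0}$ to the second.

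For a $1$-Lipschitz curve $\kappa$ with $\kappa(0)=x$, we set $y=f(x)$ and
\begin{align*}
b^\pm(t)&=Lt-d^\pm(\kappa(\mp t))+d^\pm(x)\\
&=\big[Lt-d(y,f\kappa(\mp t))\big]+\ex\big(p^\pm,y,f\kappa(\mp t)\big).
\end{align*}
These functions are nondecreasing, and $w^\pm(x)$ is the minimum of $\int e^{-t}b^\pm$.

Let $\omega=\pi-\angle_y(p^-,p^+)$, so that $|\nabla\beta(y)|=\cos(\omega/2)$. By Lemma \ref{P},
$$L-\Lip_xu^0\gtrsim w^-(x)+w^+(x)+\omega^2 .$$
Take for the two halves of $\kappa$ the minimizers of $w^\pm(x)$, and set $b=b^-+b^++\omega^2$. If $t\ge1$ and $b(t)$ is small, (G2) shows that the angle at $y$ between $f\kappa(t)$ and $f\kappa(-t)$ is $\pi-O(\sqrt{b(t)})$. Then $D_\kappa(t)\lesssim b(t)$ by (G1). The remark gives $r(x)^2\lesssim w^-(x)+w^+(x)+\omega^2$, which proves the first claim.

Now take $\kappa=c(s+\cdot)$ with $|s|\le2$, which is an $O(\rho)$-line. Let $e_t$ be the direction of $f\kappa(t)$ seen from $y$. If $1\le k\le t\le k+1$ and $D_\kappa(t)$ is small, then $f\kappa(k)$ is within $O(\rho e^{k/2})$ of $[y,f\kappa(t)]$, by (\ref{defect}) and (G1). So $\angle(e_k,e_t)\lesssim\rho e^{k/2-Lk}$ by (G3). Summing, we get $e_t=e_1+O(\rho)$ for all $t\ge1$ such that $D_\kappa(t)$ is small. Likewise $e_{-t}=e_{-1}+O(\rho)$, and $e_{-1}=-e_1+O(\rho)$ by (G2). This applies in particular to the directions of $p^\pm$. By (G1), we obtain $d(y,\sigma)\lesssim\rho$, and $b^\pm(t)\lesssim D_\kappa(t)+\rho^2$ at all these times. The remark gives $w^\pm(c(s))\lesssim\rho^2$.

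It follows that each of the $L$-Lipschitz functions $d^-,Pd^-,-d^+,-Pd^+$ increases by $4L-O(\rho^2)$ from $c(-2)$ to $c(2)$. Such a function $u$ is flat on $B(1,1)$, because
$$u(c(2))-L\,d(\cdot,c(2))\le u\le u(c(-2))+L\,d(\cdot,c(-2)),$$
and $d(\cdot,c(\pm2))\le2\mp\tau+O(\rho^2+|\nu|^2)$ by (G6). The remaining claims follow.
\end{proof}

We next compare these objects for two nearby lines. For a $0$-line, $\sigma$ denotes its whole image.

\begin{lm}\label{compare}
Let $c'$ be a $\rho'$-line with $0\le\rho'\lesssim\rho$. Assume that the axes of $c$ and $c'$, restricted to $[-1,1]$, pass within $O(\rho)$ of each other. Then the points of $\sigma$ at bounded distance from $f(z)$ are within $O(\rho^L)$ of $\sigma'$.

If $\rho'\asymp\rho$, then, after possibly reversing $c'$, there is a constant $a$ such that:
\begin{itemize}
\item $\nabla\beta-\nabla\beta'=O(\rho^L)$ at bounded distance from $f(z)$;
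\item $\beta-\beta'=a+O(\rho^{1+L})$ at those of these points which are within $O(\rho)$ of $\sigma$;
\item $u^0-u'^0=a+O(\rho^{1+L})$ on $B(1,C\rho)$, for each fixed $C$.
\end{itemize}
\end{lm}

\begin{proof}
By points 2 and 3 of Lemma \ref{lines}, the two axes have tangent vectors which agree up to sign and $O(\rho)$. We orient $c'$ accordingly. By (G5) and point 1, we have $d(c(\pm T),c'(\pm T))\lesssim1$. By (\ref{defect}) and (G1), the points $p^\pm$ are then at bounded distance from points $q^\pm$ of $\sigma'$. From a point $y\in\sigma$ at bounded distance from $f(z)$, the points $q^\pm$ are seen under an angle $\pi-O(\rho^L)$, by (G3). So $d(y,\sigma')\lesssim\rho^L$ by (G1).

If $\rho'\asymp\rho$, then $d(p^\pm,p'^\pm)\lesssim1$, and the first item follows from (G3). Along $\sigma$, each gradient $\nabla d(p'^\pm,\cdot)$ is a unit vector within $O(\rho^L)$ of $\mp\dot\ell$. Hence $(\beta'\circ\ell)'=1-O(\rho^{2L})$, and the second item follows.

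For the third, it remains to show that $w^\pm-w'^\pm=O(\rho^{1+L})$ on the box. Let $\kappa$ be the optimal curve for $w^-(x)$. Let $q$ be the velocity of $f\circ\kappa$, and let $n,n'$ be the gradients of $d(p^-,\cdot)$ and $d(p'^-,\cdot)$ along it. An integration by parts gives
$$w^-(x)=\int_0^\infty e^{-t}(L-\langle n,q\rangle)\,dt,\qquad w'^-(x)\le\int_0^\infty e^{-t}(L-\langle n',q\rangle)\,dt .$$
By Lemma \ref{P}, the curve $f\circ\kappa$ stays at distance at least $LT-O(1)$ from $p^-$, so $|n-n'|\lesssim\rho^L$ at all times. Since $|q|\le L$, we have $|q-Ln|^2\le2L(L-\langle n,q\rangle)$, hence
$$\langle n-n',q\rangle=\langle n-n',q-Ln\rangle+\tfrac L2|n-n'|^2\lesssim\rho^L\sqrt{L-\langle n,q\rangle}+\rho^{2L}.$$
Integrating, we get $w'^--w^-\lesssim\rho^L\sqrt{w^-}+\rho^{2L}\lesssim\rho^{1+L}$, by Lemma \ref{margin}. The reverse inequality and the case of $w^+$ are symmetric.
\end{proof}

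We can now build the models. For $z\notin\lambda$ close to $\lambda$, we use the line $c_z$ with $\rho=r(z)$, and we index the objects above by $z$.

\begin{lm}\label{model}
There are smooth functions $u_z$ on the tubes $\T_z$ such that the maps $g_z=\ell_z\circ u_z$ and the unit vectors $e_z=\dot\ell_z\circ u_z$ have the following properties at each $x\in\T_z$, with $r=r(x)$.
\begin{enumerate}
\item We have $|\Hess u_z|\lesssim1$, $\nabla u_z=L\partial_\tau+O(r)$ and $L-|\nabla u_z|\gtrsim r^2$.
\item The vector $\exp^{-1}_{g_z}f$ is $O(r)$, and its component along $e_z$ is $O(r^2)$.
\item If $x\in\T_{z'}$ as well, then $e_{z'}=\pm e_z+O(r^L)$ and $dg_{z'}=dg_z+O(r)$. The vector $\exp^{-1}_{g_z}g_{z'}$ is $O(r^L)$, and its component along $e_z$ is $O(r^{1+L})$.
\end{enumerate}
\end{lm}

\begin{proof}
We start with $u_z=\Lambda u^0_z$, for a small parameter $t$ independent of $z$. Let $u$ be $L$-Lipschitz and flat. For $d(x,x')\lesssim t$, (G6) shows that $u(x')-d(x,x')^2/2t$ is equal to
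$$u(z)+L\tau+\frac{L^2t}2-\frac{(\tau'-\tau-Lt)^2+|\nu'-\nu|^2}{2t}+O(\rho^2+|\nu|^2+|\nu'-\nu|^2),$$
with a constant independent of $t$. We compare a maximizer $x'$ with the point $(\tau+Lt,\nu)$. For small $t$, this gives
\begin{equation}\label{local}
|\nu'-\nu|\lesssim\sqrt t\,(\rho+|\nu|),\qquad Q^+_tu(x)=u(z)+\tfrac12L^2t+L\tau+O(\rho^2+|\nu|^2).
\end{equation}
The same holds for $Q^-_t$, with the opposite shift. The shifts cancel in $\Lambda$, so
$$u_z=\beta_z(f(z))+L\tau+O(\rho^2+|\nu|^2)\qquad\text{on }B_z(1/2,1/2).$$
We fix $t$ so small that, by (\ref{local}), the contact points of each $x\in\T_z$ lie in $B_z(\e_0,\e_0\rho)$. Lemmas \ref{LL}, \ref{tube} and \ref{margin} then give $L-|\nabla u_z|\gtrsim r^2$ and the bound on the Hessian. Taylor's formula at distance $\rho$ from $x$ gives $\nabla u_z=L\partial_\tau+O(r)$.

The second point follows from $d(f(x),\sigma_z)\lesssim r$ and $\beta_z(f(x))-\beta_z(g_z(x))=O(r^2)$, by expanding $\beta_z$ at $g_z(x)$.

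For the third point, we have $r(z)\asymp r(z')$, so Lemma \ref{compare} applies. Since $\Lambda$ is odd, reversing $c_{z'}$ does not change $g_{z'}$. By (\ref{local}), the values at $x$ of $\Lambda u^0_z$ and $\Lambda u^0_{z'}$ are unchanged if the extrema are restricted to suitable common boxes inside $B_z(1,C\rho)$. Therefore $u_z(x)-u_{z'}(x)=a+O(r^{1+L})$. The point $g_{z'}(x)$ is within $O(r^L)$ of $\sigma_z$, and
$$\beta_z(g_{z'}(x))=u_{z'}(x)+a+O(r^{1+L})=\beta_z(g_z(x))+O(r^{1+L}).$$
This gives the two estimates on $\exp_{g_z}^{-1}g_{z'}$. The estimate on $e_{z'}$ follows from $e_z=\nabla\beta_z(g_z)$, and that on $dg_{z'}$ from the first point.

Finally, we make $u_z$ smooth by a convolution in Fermi coordinates. This keeps the Hessian bounded. If the kernel is concentrated enough, it changes $u_z$ by less than $r(z)^{1+L}$ in $C^1$, and all the estimates persist.
\end{proof}

\section{Proof of Theorem \ref{main}}

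We take the tubes $\T_i$ and the functions $\chi_i$ of Lemma \ref{unity}, with centers $z_i$, and we choose the models $g_i$ equivariantly. We define $g:U\to Y$ as the barycenter of the $g_i$ with weights $\chi_i$ on $U\setminus\lambda$, and as $f$ on $\lambda$. We also set $\tilde r=\sum\chi_i\,r(z_i)$, extended by $0$ on $\lambda$. Both are smooth outside $\lambda$, and
$$\tilde r\asymp r,\qquad|d\tilde r(v)|\lesssim m(v),\qquad d(f,g)\lesssim r .$$
In particular they are continuous. Let us check the two other inequalities of (\ref{four}).

Let $v$ be a unit vector at $x\in U\setminus\lambda$, and $m=m(v)$. We consider only the indices such that $x\in\T_i$. We denote one of them by $1$, and set $e=e_1$. The angle between $v$ and $\R\nabla u_i$ is $\theta(v)+O(r)$, so point 1 of Lemma \ref{model} gives $L-|du_i(v)|\gtrsim m^2$. In normal coordinates centered at $g(x)$, formula (\ref{bar}) reads $dg(v)=A+E$, where
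$$A=\sum_i\chi_i\,du_i(v)\,e_i,\qquad E=\sum_id\chi_i(v)\,(g_i-g_1)+O(r^{2L}).$$
For small $r$ we have $L-|A|\gtrsim m^2$. By point 3 of Lemma \ref{model} and Lemma \ref{unity}, the vector $A$ is within $O(r^L)$ of $\R e$, and
$$|E|\lesssim r^{L-1}m,\qquad|\langle E,e\rangle|\lesssim r^Lm .$$
Since $r\le m$, it follows that $|dg(v)|^2=|A|^2+O(r^{L-1}m^2)$. As $L>1$, we conclude that
\begin{equation}\label{strict}
L-|dg(v)|\gtrsim m(v)^2
\end{equation}
if $U$ is small enough. Moreover, $dg(v)$ is within $O(m)$ of $\R e$, while $\exp_g^{-1}f$ is $O(r)$ with a component $O(r^2)$ along $e$. Their scalar product is thus $O(rm)$.

Lemma \ref{glue} now provides an optimal map $G$, smooth outside $\lambda$ and equal to $g$ near $\lambda$. It is within $O(\sup_Ur)$ of $f$, which gives the density, in view of Lemma \ref{smooth}. It remains to prove that $g$ is $C^{1,\alpha}$.

In a chart of $Y$, the barycenter can be written $g=g_1+\sum_iM_i\cdot(g_i-g_1)$, where the matrices $M_i$ are smooth functions of the weights $\chi_j$ and of the points $g_j$. The second derivatives of the $g_i$ are bounded, $d(g_i-g_1)=O(r)$, and $g_i-g_1=O(r^L)$. With Lemma \ref{unity}, we obtain
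\begin{equation}\label{hess}
|d^2g|\lesssim1+r\cdot r^{-1}+r^L\cdot r^{-2}\lesssim r^{\alpha-1}\qquad\text{on }U\setminus\lambda .
\end{equation}
By Campanato's criterion \cite{Ca}, it is enough to show that, in charts, $g$ is within $O(\rho^{1+\alpha})$ of an affine map on each small ball, of center $x$ and radius $\rho$. If $\rho\le\e_0r(x)/2$, then $r\gtrsim\rho$ on the ball by Lemma \ref{tube}, and this follows from (\ref{hess}).

Otherwise, we view $c_x$ as a $(2\rho/\e_0)$-line, with associated objects $\sigma,\ell,\beta,\tau$. Let $x'$ be a point of the ball, so that $r(x')\lesssim\rho$. If $x'\notin\lambda$, let $\sigma'$ be the segment associated to a tube $\T_i$ containing $x'$. If $x'\in\lambda$, let $\sigma'$ be the image of its leaf. In both cases, $g(x')$ is within $O(\rho^L+\rho^2)$ of the projection of $f(x')$ on $\sigma'$, by Lemma \ref{model}. By Lemma \ref{compare}, the geodesics $\sigma$ and $\sigma'$ are $O(\rho^L)$-close along a segment of length $2$ centered near $f(x)$. So the projections of $f(x')$ on $\sigma$ and on $\sigma'$ differ by $O(\rho^L)$. By Lemma \ref{margin}, the projection on $\sigma$ is $\ell\big(\beta(f(x))+L\tau(x')+O(\rho^2)\big)$. Altogether,
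\begin{equation}\label{expansion}
g(x')=\ell\big(\beta(f(x))+L\tau(x')\big)+O(\rho^{1+\alpha}).
\end{equation}
The main term has bounded second derivatives in $x'$, which ends the proof.\qed

\medskip
At a point of $\lambda$, formula (\ref{expansion}) gives $|dg(v)|=L\cos\theta(v)$. Hence (\ref{strict}) holds on $\lambda$ as well.

\section{Proof of Theorem \ref{sharp}}

Here $X=Y=\Hy^2$ and Hypothesis \ref{h2} holds. Assume first that $\lambda/\Gamma$ is a finite union of closed geodesics. In Fermi coordinates near each leaf $\gamma$, we set $g(\tau,\nu)=f(\gamma(\tau))$ and $\tilde r=|\nu|$. We take $m=|\nu|+\theta$, where $\theta$ is the angle between $v$ and $\R\partial_\tau$. Then $|dg(v)|=L\cos\theta/\cosh\nu$, $|d\tilde r(v)|=\sin\theta$ and $d(f,g)\le L|\nu|$. The component of $\exp_g^{-1}f$ along $f(\gamma)$ is $O(\nu^2)$, by Lemma \ref{margin} applied to the leaf with $\rho=|\nu|$. So Lemma \ref{glue} applies, and gives a $C^\infty$ optimal map.

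Assume now that $\lambda/\Gamma$ is not of this form, and let $h$ be extremal. It is a quasi-isometry, so it sends distinct leaves to disjoint geodesics. Let $\gamma\ne\gamma'$ be two leaves such that $\delta=d(\gamma'(0),\gamma)$ is small. We have
\begin{align*}
\sinh d(\gamma'(t),\gamma)&=A\cosh t+B\sinh t,\\
\sinh d(h\gamma'(t),h\gamma)&=A'\cosh Lt+B'\sinh Lt,
\end{align*}
with $|B|\le A=\sinh\delta$ and $|B'|\le A'$, by disjointness. The maxima of these two functions on $[-t,t]$ are thus $\asymp\delta e^t$ and $\asymp A'e^{Lt}$. We take $t=\log(1/\delta)+C$, with a large constant $C$. Since $h$ is a quasi-isometry, the second maximum is then $\asymp1$, that is,
\begin{equation}\label{power}
A'\asymp\delta^L .
\end{equation}
Some leaf $\gamma$ is not isolated. Along a perpendicular to $\gamma$, let $k(s)$ be the signed distance from the image point to $h\gamma$. We have $k(0)=0$, and $|k(s_j)|\asymp|s_j|^L$ along a sequence $s_j\to0$, by (\ref{power}). If $h$ is $C^{1,\alpha'}$, this forces $k'(0)=0$ and then $1+\alpha'\le L$.

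Suppose next that $h$ is $C^2$. For an oriented leaf $\gamma$, let $b$ be the arclength coordinate of the projection on $h\gamma$, and let $u=b\circ h$. On $\gamma$, we have $\nabla u=L\dot\gamma$. The formula $q(\dot\gamma)=L^{-1}\partial_\nu^2u$ defines a continuous function on $\hat\lambda/\Gamma$. Let $\gamma'$ be as above, oriented like $\gamma$, and let $e'$ be the unit tangent vector of $h\gamma'$. Since $dh(\dot\gamma')=Le'$ and $|dh|\le L$, we have $dh^*e'=L\dot\gamma'$. By (\ref{power}), $\nabla b=e'+O(\delta^L)$ at $h\gamma'(0)$, hence $\nabla u=L\dot\gamma'+o(\delta)$ at $\gamma'(0)$. Taking the $\nu$ component, we find that the distance $\delta(t)=d(\gamma'(t),\gamma)$ satisfies
\begin{equation}\label{ric}
\dot\delta/\delta=q(v)+o(1)\qquad\text{uniformly as }\delta\to0,
\end{equation}
where $v$ is the tangent vector of $\gamma$ at the nearest point. Consequently $q\to-1$ along $\gamma$ if another leaf is forward asymptotic to it. Likewise $q\to1$ in negative time if another leaf is backward asymptotic to it.

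We now use the structure of geodesic laminations \cite{CEG}. If $\lambda/\Gamma$ contains a minimal lamination $\mu$ which is not a closed geodesic, a boundary leaf of $\mu$ is asymptotic to other leaves in both directions. The unit vectors tangent to $\mu$ form one or two minimal sets, so the forward and backward limit sets of this leaf coincide. We would have both $q=-1$ and $q=1$ on this set, which is absurd. In the remaining case, some leaf spirals to a closed leaf, on which $q=-1$ for the corresponding orientation. By (\ref{ric}), this periodic orbit is an attractor in $\hat\lambda/\Gamma$, and the spiraling leaf lies in its basin. This contradicts the chain recurrence of $\lambda$ (\cite{Th}, or Theorem \ref{chain}).

It remains to give examples. On the source surface, choose a minimal lamination $\mu$ which is not a closed geodesic, and complete it to a maximal lamination. For each $L>1$, Thurston \cite[Section 4]{Th} constructs a hyperbolic surface and an $L$-Lipschitz homeomorphism onto it which stretches the leaves of $\mu$ by $L$. Every equivariant map is at bounded distance from the lift of this one. So the least constant is $L$, and an optimal map has bounded defect along the leaves of $\mu$. As these leaves are recurrent, they cannot meet the open set where $\Lip_x<L$. Hence $\mu\subset\lambda/\Gamma$.\qed

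\section{Proof of Theorem \ref{chain}}

Let $G$ be the map built in the proof of Theorem \ref{main}. We shrink $U$ so that $G=g$ near $\overline U$, and (\ref{strict}) then holds for $G$ on $U$.

Consider the line field on $U$ which is tangent to the leaves on $\lambda$, and is spanned elsewhere by $\sum\pm\chi_i\partial_{\tau_i}$, with signs that make the terms nearly parallel. Its unit vectors form a double cover $\hat U\supset\hat\lambda$ of $U$, with an involution $\iota$ and a tautological unit vector field $V=\pm v_x+O(r)$. Outside $\lambda$, Lemmas \ref{tube} and \ref{unity} and (G6) give
\begin{equation}\label{V}
|\nabla_vV|\lesssim m(v).
\end{equation}
With Lemma \ref{lines}, this shows that $V$ is Lipschitz. The leaves are geodesics and integral curves of $V$, so (\ref{V}) also holds at the points of $\lambda$ where $V$ is differentiable.

Define the cost of a unit speed curve $\kappa$ in $\hat U$ as $\int(\tilde r^2+|\dot\kappa-V|^2)\,dt$. Fix $v_0\in\hat\lambda$. Let $\psi_0(x)$ be the minimum of $1$ and of the infimum of the costs of the curves from $\Gamma v_0$ to $x$. The function $\psi=\psi_0-\psi_0\circ\iota$ is bounded, invariant, odd and locally uniformly Lipschitz. Almost everywhere, it satisfies
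\begin{equation}\label{psi}
d\psi(v)\le2\big(\tilde r^2+|v-V|^2\big)\qquad\text{for all unit vectors }v .
\end{equation}
The vector field $\psi V$ descends to $U$. With a cutoff $\xi$ as in Lemma \ref{glue}, we set
$$\Phi(x)=\exp_x(\e\,\xi\psi V).$$

We claim that $G\circ\Phi$ is extremal for small $\e>0$. On the closure of $\{0<\xi<1\}$, we have $|d\Phi|\le1+O(\e)$, and $|dG|$ is uniformly less than $L$ near this set, so there is nothing to prove there. Where $\xi=1$, let $v$ be a unit vector at a point of differentiability, and $m=m(v)$. We choose the sheet on which $\langle v,V\rangle\ge0$, and write $v^\perp$ for the part of $v$ normal to $V$. Then $|v^\perp|\le|v-V|\lesssim m$.

We decompose $w=d\Phi(v)$ along the geodesic directed by $V$. By the Jacobi equation and (\ref{V}), its tangential component is $\langle v,V\rangle+\e\,d\psi(v)$, and its normal component is $v^\perp+O(\e m)$. Using (\ref{psi}) when $m$ is small, and the bound on $d\psi$ otherwise, we get
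$$1/2\le|w|\le1+O(\e m^2).$$
The point $\Phi(x)$ lies in the tube of $x$, or on its leaf if $x\in\lambda$. By Lemma \ref{tube} and the formula for the normal component, $m(w/|w|)\gtrsim m$. Then (\ref{strict}) gives $|dG(w)|\le L$ for small $\e$, which proves the claim.

By Hypothesis \ref{h1}, both $G$ and $G\circ\Phi$ stretch the leaf $\gamma$ directed by $v_0$. Since $\Phi(\gamma(t))=\gamma\big(t+\e\psi(\varphi_tv_0)\big)$, the function $\psi$ is constant along the orbit of $v_0$. Orbits in $\hat\lambda$ have zero cost, so $\psi_0$ and $-\psi_0\circ\iota$ are both nonincreasing along it. They are thus both constant, and $\psi_0(\varphi_{-1}v_0)=\psi_0(v_0)=0$.

Consequently, there are curves of arbitrarily small cost and of length at least $1$ from $v_0$ to $\Gamma v_0$. Cut such a curve into pieces of length between $1$ and $2$. Each piece contains a point where $\tilde r$ is small, which is therefore close to $\hat\lambda$. Since $\int|\dot\kappa-V|^2$ is small and $V$ is Lipschitz, Gronwall's lemma shows that the piece is uniformly close to an orbit segment in $\hat\lambda$. These segments form the required closed chain.\qed

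\appendix
\section{The compact case}

We prove that Hypothesis \ref{h3} implies Hypothesis \ref{h1}, following \cite{GK}.

Cover $X\setminus\lambda$ by countably many open sets $O_k$, on each of which some extremal map $f_k$ has Lipschitz constant less than $L$. Starting from any extremal map $h_0$, set $h_k=(1-\e_k)h_{k-1}+\e_kf_k$. If the $\e_k>0$ decrease fast enough, the maps $h_k$ converge to an optimal map. By compactness, $\lambda$ is not empty.

Let $f$ be any optimal map, let $x\in\lambda$, and let $\Sigma$ be the sphere of center $x$ and radius $\delta$, where $\delta$ is less than the injectivity radius of $X/\Gamma$. Suppose that some $y\in Y$ satisfies $\max_{q\in\Sigma}d(y,f(q))<L\delta$. The map equal to $f$ on $\Sigma$ and to $y$ near $x$ is then $L$-Lipschitz. By \cite{LS}, a $1$-Lipschitz map from a subset of a space of curvature $\ge-1$ into a complete CAT$(-1)$ space extends to the whole space with the same constant. Applying this to $(X,Ld)$, we can modify $f$ in the ball and in its translates, and get an extremal map which is constant near $x$. This contradicts $x\in\lambda$.

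So the maximum is minimal at $y=f(x)$, with value $L\delta$. Hence there are points $q_i\in\Sigma$ with $d(f(x),f(q_i))=L\delta$, and positive weights $a_i$, such that the directions $e_i$ of the $f(q_i)$ satisfy $\sum a_ie_i=0$. Let $v_i$ be the direction of $q_i$ at $x$. If $\theta=\angle(v_i,v_j)$, $\theta'=\angle(e_i,e_j)$ and $s=\sinh^2\delta$, hinge comparison in both spaces gives
$$F(s)\sin^2\tfrac{\theta'}2\le F\big(s\sin^2\tfrac\theta2\big).$$
Thus $\theta'\le\theta$, with strict inequality unless $\theta\in\{0,\pi\}$. It follows that
$$0=\Big|\sum a_ie_i\Big|^2\ge\Big|\sum a_iv_i\Big|^2,$$
so all these inequalities are equalities. Some pair therefore has $\theta=\theta'=\pi$, and $f$ stretches a diameter of $\Sigma$.

The same strict inequality shows that two stretched segments cannot cross. A stretched segment lies in $\lambda$, so the diameter can be continued to a complete stretched geodesic, the only one through $x$. Finally, if $h$ is extremal, the optimal map $(f+h)/2$ stretches a geodesic through $x$. By convexity, $f$ and $h$ both stretch it, so it is the same geodesic.\qed

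\begin{thebibliography}{CEG87}
\bibitem[AF15]{AF} D.~Azagra and J.~Ferrera. Regularization by sup-inf convolutions on Riemannian manifolds: an extension of Lasry--Lions theorem to manifolds of bounded curvature. \emph{J. Math. Anal. Appl.}, 423, 2015.

\bibitem[Ber07]{Be07} P.~Bernard. Existence of $C^{1,1}$ critical sub-solutions of the Hamilton--Jacobi equation on compact manifolds. \emph{Ann. Sci. \'Ecole Norm. Sup.}, 40:445--452, 2007.

\bibitem[Ber10]{Be10} P.~Bernard. Lasry--Lions regularization and a lemma of Ilmanen. \emph{Rend. Semin. Mat. Univ. Padova}, 124:221--229, 2010.

\bibitem[BH99]{BH} M.~Bridson and A.~Haefliger. \emph{Metric spaces of non-positive curvature}. Springer, 1999.

\bibitem[BZ13]{BZ} P.~Bernard and M.~Zavidovique. Regularization of subsolutions in discrete weak KAM theory. \emph{Canad. J. Math.}, 65, 2013.

\bibitem[Cam64]{Ca} S.~Campanato. Propriet\`a di una famiglia di spazi funzionali. \emph{Ann. Scuola Norm. Sup. Pisa}, 18:137--160, 1964.

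\bibitem[CEG87]{CEG} R.~Canary, D.~Epstein and P.~Green. Notes on notes of Thurston. In \emph{Analytical and geometric aspects of hyperbolic space}. Cambridge Univ. Press, 1987.

\bibitem[CT25]{CT} A.~Calderon and J.~Tao. Deflating hyperbolic surfaces and the shapes of optimal Lipschitz maps. arXiv:2510.19930.

\bibitem[DK25]{DK} X.~Dai and G.~Knieper. Maximal stretch and Lipschitz maps on Riemannian manifolds of negative curvature. arXiv:2507.02617.

\bibitem[DU22]{DU} G.~Daskalopoulos and K.~Uhlenbeck. Analytic properties of stretch maps and geodesic laminations. arXiv:2205.08250.

\bibitem[ES08]{ES} L.~C. Evans and O.~Savin. $C^{1,\alpha}$ regularity for infinity harmonic functions in two dimensions. \emph{Calc. Var. Partial Differential Equations}, 32:325--347, 2008.

\bibitem[FLM24]{FLM} J.~Farre, O.~Landesberg and Y.~Minsky. Classification of horocycle orbit closures in $\mathbb Z$-covers. arXiv:2409.10004.

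\bibitem[FS04]{FS} A.~Fathi and A.~Siconolfi. Existence of $C^1$ critical subsolutions of the Hamilton--Jacobi equation. \emph{Invent. Math.}, 155:363--388, 2004.

\bibitem[GK17]{GK} F.~Gu\'eritaud and F.~Kassel. Maximally stretched laminations on geometrically finite hyperbolic manifolds. \emph{Geom. Topol.}, 21:693--840, 2017.

\bibitem[GW79]{GW} R.~Greene and H.~Wu. $C^\infty$ approximations of convex, subharmonic, and plurisubharmonic functions. \emph{Ann. Sci. \'Ecole Norm. Sup.}, 12:47--84, 1979.

\bibitem[Kar77]{Ka} H.~Karcher. Riemannian center of mass and mollifier smoothing. \emph{Comm. Pure Appl. Math.}, 30:509--541, 1977.

\bibitem[LL86]{LL} J.-M. Lasry and P.-L. Lions. A remark on regularization in Hilbert spaces. \emph{Israel J. Math.}, 55:257--266, 1986.

\bibitem[LS97]{LS} U.~Lang and V.~Schroeder. Kirszbraun's theorem and metric spaces of bounded curvature. \emph{Geom. Funct. Anal.}, 7:535--560, 1997.

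\bibitem[Mat91]{Ma} J.~Mather. Action minimizing invariant measures for positive definite Lagrangian systems. \emph{Math. Z.}, 207:169--207, 1991.

\bibitem[Mos26]{Mo} R.~Moser. A characterisation of $\infty$-harmonic maps in terms of $1$-currents. arXiv:2606.10897.

\bibitem[PW22]{PW} H.~Pan and M.~Wolf. Ray structures on Teichm\"uller space. Preprint, 2022.

\bibitem[Thu98]{Th} W.~Thurston. Minimal stretch maps between hyperbolic surfaces. arXiv:math/9801039.
\end{thebibliography}

\end{document}
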